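\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{subthm}{Theorem}[subsection]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\U}{\mathcal U}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Uniform exactness]{Uniform exactness of linear, hyperbolic and mapping class groups}
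\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By averaging nested cutoffs in trees and in spaces of ultrametric norms, we prove that every finitely generated linear group is uniformly exact. Thus any $k$ group elements have completely positive approximations of a rank that depends only on $k$ and on the error. We prove the same for hyperbolic groups, for mapping class groups, for groups hyperbolic relative to uniformly exact subgroups, and for the class of all discrete subgroups of $\GL_d(\C)$. It follows that every convergent sequence of marked subgroups of such a group converges strongly. It also follows that the spectral gaps of the $k$--tuples in a finitely generated linear or hyperbolic group form a well--ordered set.
\end{abstract}
\maketitle

\section{Introduction.}

A discrete group is exact if the unitaries of its regular representation can be approximately factored through matrix algebras by completely positive maps. (See \cite{BO} for an account of the subject.) The principal examples are hyperbolic groups \cite{Ad}, linear groups \cite{GHW} and mapping class groups \cite{Ha,Ki}. In these theorems the size of the matrices depends on the lengths of the elements being approximated. Ozawa \cite{Oz26} has recently introduced \emph{uniform exactness}, in which only the number of elements is allowed to matter. He proved it for a class of groups containing the free groups and their limit groups, and showed that it turns convergence of marked groups into convergence of reduced $C^*$--norms. Earlier, Louder and Magee \cite{LM} had constructed particular approximations of limit groups by free groups along which the norms converge.

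This leaves the problem of whether the principal examples of exact groups are uniformly exact. To our knowledge it has been open even for $\SL_3(\Z)$. We solve it in three parts.

The first part concerns linear groups. Our main theorem (Theorem~\ref{thm:main}) says that every finitely generated subgroup of $\GL_d$ over any field is uniformly exact. Finite generation cannot be omitted. We also show that a single bound serves for all discrete subgroups of $\GL_d(\C)$ at once (Theorem~\ref{thm:discrete}).

The second part concerns hyperbolic groups and mapping class groups. Both are uniformly exact (Corollary~\ref{cor:mcg}), by a criterion for actions on finite products of hyperbolic spaces.

The third part concerns relative hyperbolicity. A finitely generated group that is hyperbolic relative to uniformly exact subgroups is uniformly exact (Theorem~\ref{thm:relhyp}). This is the uniform version of the main result of \cite{Oz06}.

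A model for our uniform rank bounds is the computation of the entropy of free product automorphisms by Brown, Dykema and Shlyakhtenko \cite[\S\S3--4]{BDS}. They let the given operators generate a nested family of subspaces, and average the corresponding projections. No single projection need be almost invariant. The average is, and its rank is controlled by the number of operators, whatever those operators may be. On Fock space, what the cutoff leaves out is then handled by approximations of the coefficient algebra. Our argument has three loosely analogous steps, in an ultraproduct of groups. The given elements generate a countable part of a tree, or a countable field. We average nested cutoffs in it, now indexed by an ordered abelian group (Lemma~\ref{lem:cutoff}). What remains is handled by approximations of the stabilizers (Proposition~\ref{prop:stab}). The chief new difficulty occurs for linear groups of higher rank, where one meets norms without an orthogonal basis and has no evident direction in which to cut. Lemma~\ref{lem:flag} provides one.

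Several ingredients are borrowed. The passage to stabilizers is a variant of an argument in \cite{Oz06}. Amenability of actions on boundaries of $\R$--trees is studied in \cite{BGH}. Valuations are used to study degenerating representations in \cite{MS}, and to prove exactness in \cite{GHW}. The space of norms is that of \cite{GI}. We use no result of \cite{Oz26} and have not been able to compare our proofs with the ones given there. We claim no novelty for the case of a single simplicial tree, or for the deduction of strong convergence from uniform exactness.

Our argument for linear groups uses finitely many absolute values, and so does not decide the following.

\begin{question}
Is $\GL_d(\C)$, regarded as a discrete group, uniformly exact?
\end{question}

\section{Preliminaries.}

\subsection{Exactness and uniform exactness.}

For a set $K$, we give $\Prob(K)\subset\ell^1(K)$ the $\ell^1$--distance. If a group acts on $Y$ and on $K$, a map $\eta:Y\to\Prob(K)$ is \emph{$(S,\epsilon)$--equivariant} if
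\[
\|s\eta(y)-\eta(sy)\|\le\epsilon\qquad(s\in S,\ y\in Y).
\]
A group $\Gamma$ is exact if and only if for every finite $S\subset\Gamma$ and $\epsilon>0$ there are a finite $F\subset\Gamma$ and an $(S,\epsilon)$--equivariant map $\Gamma\to\Prob(\Gamma)$ with values in $\Prob(F)$ \cite[\S5.1]{BO}. By rounding to a finite net in $\Prob(F)$, the map may be taken to have finitely many values.

Let $B_S(R)$ be the set of products of at most $R$ elements of $S\cup S^{-1}$. We use Ozawa's term in the following sense.

\begin{defn}\label{def:ue}
A class $\mathcal C$ of groups is \emph{uniformly exact} if for all $k$ and $\epsilon>0$ there is $R=R(k,\epsilon)$ with this property: whenever $\Gamma\in\mathcal C$ and $S\subset\Gamma$ has at most $k$ elements, there is an $(S,\epsilon)$--equivariant map $\Gamma\to\Prob(\Gamma)$ with values in $\Prob(B_S(R))$. A group $\Gamma$ is uniformly exact if $\{\Gamma\}$ is.
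\end{defn}

\subsection{Ultraproducts.}\label{sec:ultra}

Fix a free ultrafilter $\U$ on $\mathbb N$. ``Most $n$'' means all $n$ in some member of $\U$, and ${}^*X$ denotes the ultrapower of a set $X$. Throughout,
\[
G=\prod\nolimits_\U\Gamma_n
\]
is the algebraic ultraproduct of a sequence of groups. When a single group $\Gamma$ is under discussion, $G={}^*\Gamma$.

The \emph{internal} sets $\prod_\U A_n$, where $A_n\subset\Gamma_n$, form a translation invariant algebra of subsets of $G$. We equip $G$ with the $\sigma$--algebra that they generate. Every function $x\mapsto\lim_\U f_n(x_n)$, with $f_n:\Gamma_n\to\R$, is measurable. By a diagonal argument, a decreasing sequence of nonempty internal sets has nonempty intersection. Hence every finitely additive probability on the internal sets extends to a probability measure on $G$ (Loeb's construction). A map on $G$ is \emph{simple} if it takes finitely many values, each on an internal set.

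We say that a subgroup $L<G$ \emph{acts amenably} if for every finite $S\subset L$ and $\epsilon>0$ there is a simple $(S,\epsilon)$--equivariant map $G\to\Prob(L)$ with finitely supported values.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item Acting amenably passes to subgroups and to conjugates. It holds for amenable subgroups, and it holds for $L$ if it holds for all finitely generated subgroups of $L$.
\item If $\Gamma$ is exact, then the diagonal copy of $\Gamma$ in ${}^*\Gamma$ acts amenably.
\item If the subgroups $H_n<\Gamma_n$ form a uniformly exact class, then $\prod_\U H_n$ acts amenably.
\item Suppose that, for every sequence $\Gamma_n\in\mathcal C$, all finitely generated subgroups of $G$ act amenably. Then $\mathcal C$ is uniformly exact.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $H<L$, push the measures forward by an $H$--equivariant map $L\to H$. For $cLc^{-1}$, use $x\mapsto c\,\eta(c^{-1}x)c^{-1}$. For an amenable group, use a constant map. The last assertion is clear.

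(2) Take the ultrapower of an $(S,\epsilon)$--equivariant map with finitely many values.

(3) Represent a finite set $S$ by sets $S_n\subset H_n$, and let $R=R(|S|,\epsilon)$. Compose the map of Definition~\ref{def:ue} with an $H_n$--equivariant map $\Gamma_n\to H_n$. For most $n$, the ball $B_{S_n}(R+1)$ is identified with $B_S(R+1)$, compatibly with multiplication by the generators. So we may regard these maps as taking values in $\Prob(B_S(R))$. Round the values to a fixed finite $\epsilon$--net. The ultraproduct of the resulting maps is simple and $(S,3\epsilon)$--equivariant.

(4) Otherwise there are $k$, $\epsilon$ and $k$--tuples $S_n$ in $\Gamma_n\in\mathcal C$ for which the radius $n$ does not suffice. They define a $k$--tuple $S$ in $G$. Take a simple $(S,\epsilon)$--equivariant map $G\to\Prob(\langle S\rangle)$ with values $\mu_1,\dots,\mu_q\in\Prob(B_S(R))$, taken on internal sets $A^1,\dots,A^q$. For most $n$ the balls of radius $R+1$ are identified as above, the sets $A^i_n$ partition $\Gamma_n$, and $sA_n^i\cap A^j_n$ is empty whenever $sA^i\cap A^j$ is. For such $n$ the radius $R$ suffices, which is a contradiction when $n\ge R$.
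\end{proof}

\subsection{$\Lambda$--trees.}\label{sec:trees}

Let $\Lambda$ be a totally ordered abelian group. A \emph{$\Lambda$--tree} is a geodesic $0$--hyperbolic $\Lambda$--metric space whose Gromov products lie in $\Lambda$; see \cite[Chapter 2]{Ch}. Two points $a,b$ are joined by a unique segment, namely
\[
[a,b]=\{p:d(a,p)+d(p,b)=d(a,b)\}.
\]
The three sides of a triangle have exactly one common point $\med(a,b,y)$. Moreover $[a,b]\subset[a,y]\cup[b,y]$ and $[a,y]\cap[b,y]=[\med(a,b,y),y]$.

Let $X$ be a geodesic Gromov hyperbolic space, and let $\Lambda$ be the quotient of ${}^*\R$ by the convex subgroup of bounded elements. Let $T(X)$ be the quotient of ${}^*X$ in which points at bounded distance are identified. It is a geodesic $\Lambda$--metric space. The hyperbolicity constant vanishes in $\Lambda$, and $\Lambda$ is divisible, so $T(X)$ is a $\Lambda$--tree. Its median is induced by the coarse median of $X$, which assigns to a triangle a point uniformly close to its three sides.

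An isometric action of $\Gamma$ on $X$ induces one of $G={}^*\Gamma$ on $T(X)$. For $a,p,o\in T(X)$, the set $\{x\in G:p\in[a,xo]\}$ is a countable union of internal sets, and so is measurable.

\subsection{Some results from geometric group theory.}\label{sec:ggt}

We shall use the following three theorems.

\begin{thm*}\cite{BBF,HP}
The mapping class group of an orientable surface of finite type has a subgroup of finite index that acts isometrically on finitely many geodesic hyperbolic spaces $X_1,\dots,X_r$, so that an orbit map into $\prod X_i$ is a quasimedian quasi--isometric embedding. In particular, the coordinatewise coarse median of three points of the orbit is within uniformly bounded distance of the orbit.
\end{thm*}

\begin{thm*}\cite{Bow,Hr,Os}
Let $\Gamma$ be finitely generated and hyperbolic relative to finitely many subgroups. Its coned--off Cayley graph is hyperbolic and has finite asymptotic dimension. For each $q$ there is a uniform bound on the number of circuits of length $q$ through an edge.
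\end{thm*}

\begin{thm*}[Zassenhaus]\cite[Theorem 8.16]{Ra}
There is an open neighborhood $\Omega$ of $1$ in $\GL_d(\C)$ such that, for every discrete subgroup $\Delta$, the set $\Delta\cap\Omega$ lies in a connected nilpotent Lie subgroup.
\end{thm*}

\subsection{Absolute values.}\label{sec:val}

Let $k$ be a field of finite transcendence degree over its prime field. Every valuation ring $O$ of $k$ has finite rank: the rings between $O$ and $k$ form a finite chain \cite[\S\S2.3, 3.4]{EP}. We also need the following standard fact.

\begin{lem}\label{lem:places}
Let $A$ be a finitely generated integral domain. There are finitely many absolute values on its fraction field, each non--archimedean or induced by an embedding into $\C$, with the following property. For every $C$, only finitely many $a\in A$ have all the non--archimedean values at most $1$ and all the archimedean values at most $C$.
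\end{lem}

\begin{proof}
By Noether normalization, after inverting an integer $N$ in characteristic zero, $A$ is integral over $B=\mathbb F_p[t_1,\dots,t_r]$ or $B=\Z[1/N][t_1,\dots,t_r]$. On the fraction field of $B$ take the absolute value $e^{\deg}$. In characteristic zero take also the Gauss $p$--adic absolute values for $p\mid N$, and one absolute value induced by an embedding into $\C$. We use all their extensions to the fraction field of $A$, of which there are finitely many.

Suppose that $a$ satisfies the bounds. Then so do its conjugates. Its minimal polynomial has bounded degree, and its coefficients lie in $B$ because $B$ is integrally closed. The bounds force these coefficients to be constants and, in characteristic zero, to be integers of bounded size. This leaves finitely many polynomials.
\end{proof}

\section{Averaged cutoffs and stabilizers.}

Let $\Lambda$ be a countable totally ordered abelian group, and give $\Lambda^r$ the product order. The nonempty upward directed subsets of $\Lambda^r$ form a Borel subset $\mathcal D$ of $\{0,1\}^{\Lambda^r}$. Write $A_{\ge p}=\{a\in A:a\ge p\}$. Two sets $A,A'\in\mathcal D$ have \emph{the same tail} if $A_{\ge p}=A'_{\ge p}$ for some $p\in A\cap A'$.

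\begin{lem}\label{lem:cutoff}
There are Borel maps $\nu_{\ell,j}:\mathcal D\to\Prob(\Lambda^r)$, for $\ell,j\in\mathbb N$, such that $\nu_{\ell,j}(A)$ is supported in $A$ and:
\begin{enumerate}
\item for fixed $\ell$ and $p\in A$, the measure $\nu_{\ell,j}(A)$ is supported in $A_{\ge p}$ for all large $j$;
\item if $\mu\in\Lambda^r$ and the sets $A+\mu$ and $A'$ have the same tail, then
\[
\lim_\ell\limsup_j\big\|(\nu_{\ell,j}(A)+\mu)-\nu_{\ell,j}(A')\big\|=0,
\]
where $\nu+\mu$ denotes the translate of $\nu$ by $\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
Enumerate $\Lambda$ and $\Lambda^r$. Define the $i$th coordinate of $c_j(A)$ to be the largest of the first $j$ elements of $\Lambda$ that is bounded above by the $i$th coordinate of some element of $A$, or $-\infty$ if there is none. Since $A$ is directed, it has an element $\ge c_j(A)$. Let $q_j(A)$ be the first such element.

If $p\in A$, then $q_j(A)\ge c_j(A)\ge p$ for large $j$. If $A$ and $A'$ have the same tail, then $c_j(A)=c_j(A')$ for all $j$, because a tail is cofinal. Hence $q_j(A)=q_j(A')$ for large $j$.

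The cutoffs $q_j$ do not commute with translations, so we average them. Let $(F_\ell)$ be a F\o lner sequence in $\Lambda^r$, and put
\[
\nu_{\ell,j}(A)=\frac1{|F_\ell|}\sum_{\lambda\in F_\ell}\delta_{q_j(A+\lambda)-\lambda}.
\]
Assertion (1) holds because $F_\ell$ is finite. In (2), we have $\nu_{\ell,j}(A')=\nu_{\ell,j}(A+\mu)$ for large $j$. The latter measure is the translate by $\mu$ of the average above taken over $F_\ell+\mu$. So the norm in (2) is eventually at most $|F_\ell\triangle(F_\ell+\mu)|/|F_\ell|$.
\end{proof}

If $A=\Lambda=\Z$ and $F_\ell$ is an interval, then $\nu_{\ell,j}(A)$ is the uniform measure on an interval. This is the weight with which the nested projections are averaged in \cite{BDS}.

\begin{defn}
Let a countable group $L$ act measurably on $Y$, and let $K$ be a countable $L$--set. We say that $Y$ is \emph{amenable over $K$} if for every probability measure $m$ on $Y$, finite $S\subset L$ and $\epsilon>0$ there is a measurable $\beta:Y\to\Prob(K)$ with
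\[
\int\|s\beta(y)-\beta(sy)\|\,dm(y)<\epsilon\qquad(s\in S).
\]
\end{defn}

By Fatou's lemma, it is enough to find measurable maps $\beta_{\ell,j}$ with
\begin{equation}\label{eq:pointwise}
\lim_\ell\limsup_j\|s\beta_{\ell,j}(y)-\beta_{\ell,j}(sy)\|=0\qquad(s\in L,\ y\in Y).
\end{equation}

\begin{prop}\label{prop:stab}
Let $L<G$ be countable, and suppose that $G$ is amenable over a countable $L$--set $K$. If the stabilizer in $L$ of every point of $K$ acts amenably, then so does $L$.
\end{prop}

\begin{proof}
Fix a finite $S\subset L$. For a simple $\eta:G\to\Prob(L)$ with finitely supported values, put
\[
f_\eta(x)=\sum_{s\in S}\|s\eta(x)-\eta(sx)\|.
\]
We first show that $\inf_\eta\int f_\eta\,dm=0$ for every probability measure $m$ on $G$.

Given $\epsilon$, choose $\beta$ as in the definition, and a finite $K_0\subset K$ with $\int\beta(x)(K\setminus K_0)\,dm<\epsilon$. Choose a representative of each orbit in $K$. Write each $p\in K$ as $g_p\bar p$, where $\bar p$ is the representative and $g_p\in L$. The element $g_{sp}^{-1}sg_p$ lies in the stabilizer $L_{\bar p}$. For each representative $\bar p$, choose a simple $\zeta_{\bar p}:G\to\Prob(L_{\bar p})$ that is $\epsilon$--equivariant for the finitely many such elements with $s\in S$ and $p\in K_0\cap L\bar p$. The maps $\theta_p(x)=g_p\zeta_{\bar p}(g_p^{-1}x)$ then satisfy
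\[
\|s\theta_p(x)-\theta_{sp}(sx)\|\le\epsilon\qquad(s\in S,\ p\in K_0,\ x\in G).
\]
Put $\eta'(x)=\sum_p\beta(x)(p)\,\theta_p(x)$. We have
\[
\|s\eta'(x)-\eta'(sx)\|\le\epsilon+2\beta(x)(K\setminus K_0)+\|s\beta(x)-\beta(sx)\|,
\]
and the integral of the right side is less than $4\epsilon$. Since the internal sets generate the $\sigma$--algebra, $\eta'$ can be approximated in $L^1(m+\sum_{s\in S}s_*m)$ by simple maps with finitely supported values. This proves the claim.

Suppose now that $c=\inf_\eta\max f_\eta>0$. In the space of simple real functions with the supremum norm, the functions dominating some $f_\eta$ form a convex set. It is disjoint from the open convex set $\{f:\max f<c\}$. The Hahn--Banach theorem gives a positive unital functional that is at least $c$ on every $f_\eta$. By \S\ref{sec:ultra} it is integration against a probability measure, contrary to the claim.
\end{proof}

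\section{Actions on products of hyperbolic spaces.}

In a finite product of trees, medians are taken coordinatewise and $[a,y]=\prod_i[a_i,y_i]$.

\begin{prop}\label{prop:trees}
Let $G$ act isometrically on $\Lambda'$--trees $T_1,\dots,T_r$. Let $M\subset\prod T_i$ be $G$--invariant and closed under medians, and let $o\in M$. Assume that $\{x\in G:p\in[a,xo]\}$ is measurable for all $a,p\in M$. Then, for every countable $L<G$, the space $G$ is amenable over a countable $L$--invariant subset of $M$.
\end{prop}

\begin{proof}
Let $D_i$ be the closure of $Lo_i$ under medians, and put $D=M\cap\prod D_i$. This set is countable and $L$--invariant; fix an enumeration of it. Let $\Lambda<\Lambda'$ be the countable group generated by the distances in the sets $D_i$.

For $a\in D$ and $y\in M$ put $\rho(a,y)=[a,y]\cap D$. The map
\[
d_a:\rho(a,y)\to\Lambda^r,\qquad d_a(p)=(d(a_i,p_i))_i,
\]
is injective, and $d_a(p')\ge d_a(p)$ if and only if $p'\in\rho(p,y)$. If $p,p'\in\rho(a,y)$, then $\med(p,p',y)$ lies in $M$, and its $i$th coordinate is whichever of $p_i,p'_i$ is nearer to $y_i$. So it lies in $\rho(p,y)\cap\rho(p',y)$. Therefore the image $A(a,y)$ of $d_a$ belongs to $\mathcal D$.

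Let $\beta^a_{\ell,j}(y)\in\Prob(D)$ correspond to $\nu_{\ell,j}(A(a,y))$ under $d_a$. Then
\begin{equation}\label{eq:natural}
s\beta^a_{\ell,j}(y)=\beta^{sa}_{\ell,j}(sy)\qquad(s\in L).
\end{equation}
It remains to remove the dependence on $a$.

Write $a\sim_yb$ if $\rho(a,y)$ meets $\rho(b,y)$. By directedness this is an equivalence relation on $D$. If $p$ is a common point, then $d_b=d_a+\mu$ on $\rho(p,y)$, where $\mu=d_b(p)-d_a(p)$. So $A(a,y)+\mu$ and $A(b,y)$ have the same tail. The two parts of Lemma~\ref{lem:cutoff} give
\begin{equation}\label{eq:sametail}
\lim_\ell\limsup_j\|\beta^a_{\ell,j}(y)-\beta^b_{\ell,j}(y)\|=0\qquad\text{if }a\sim_yb.
\end{equation}

We claim that $\sim_y$ has at most $2^r$ classes. Consider first the analogous equivalence relation on a single $D_i$. The median of $a_i,b_i,c_i\in D_i$ belongs to $D_i$. It lies on at least two of $[a_i,y_i]$, $[b_i,y_i]$ and $[c_i,y_i]$, since the union of any two of these contains it. So the relation on $D_i$ has at most two classes. Next suppose that $a,b\in D$ are equivalent in each coordinate, say $p_i\in[a_i,y_i]\cap[b_i,y_i]\cap D_i$. Then $\med(a_i,b_i,y_i)=\med(a_i,b_i,p_i)\in D_i$. Hence $\med(a,b,y)\in D$, and $a\sim_yb$. This proves the claim.

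Let $\beta_{\ell,j}(y)$ be the average of the measures $\beta^a_{\ell,j}(y)$, where $a$ runs over the first elements of the classes of $\sim_y$. An element $s\in L$ maps the classes of $\sim_y$ bijectively onto those of $\sim_{sy}$. So \eqref{eq:natural} and \eqref{eq:sametail} give \eqref{eq:pointwise} for the maps $x\mapsto\beta_{\ell,j}(xo)$. These maps are measurable, being Borel functions of the countably many conditions $p\in[a,xo]$ with $a,p\in D$.
\end{proof}

\begin{thm}\label{thm:product}
Let an exact group $\Gamma$ act isometrically on geodesic hyperbolic spaces $X_1,\dots,X_r$, and let $o\in\prod X_i$. Assume that $\{g:d(o,go)\le C\}$ is finite for every $C$. Assume also that the coordinatewise coarse median of three points of $\Gamma o$ is within uniformly bounded distance of $\Gamma o$. Then $\Gamma$ is uniformly exact.
\end{thm}

\begin{proof}
Let $M$ be the $G$--orbit of $o$ in $\prod T(X_i)$. By the second assumption, $M$ is closed under medians. By the first, the stabilizer of $o$ is the diagonal copy of $\Gamma$. So the stabilizer of every point of $M$ acts amenably, by Lemma~\ref{lem:basic}(1),(2). Propositions~\ref{prop:trees} and~\ref{prop:stab} show that every countable subgroup of $G$ acts amenably. Now apply Lemma~\ref{lem:basic}(4).
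\end{proof}

\begin{cor}\label{cor:mcg}
Hyperbolic groups, and mapping class groups of orientable surfaces of finite type, are uniformly exact.
\end{cor}

\begin{proof}
These groups are exact \cite{Ad,Ha,Ki}. For a hyperbolic group, apply Theorem~\ref{thm:product} to its Cayley graph. For a mapping class group $\Gamma$, the theorem and \S\ref{sec:ggt} give a uniformly exact subgroup $\Gamma_0$ of finite index. A constant map shows that $G$ is amenable over the finite set $G/{}^*\Gamma_0$. The result follows from Proposition~\ref{prop:stab} and Lemma~\ref{lem:basic}.
\end{proof}

\begin{thm}\label{thm:relhyp}
Let $\Gamma$ be finitely generated and hyperbolic relative to finitely many uniformly exact subgroups. Then $\Gamma$ is uniformly exact.
\end{thm}

\begin{proof}
Let $X$ be the coned--off Cayley graph, and $o$ a vertex. Let $Y$ be the connected component of $o$ in the graph ${}^*X$. Since $\Gamma$ acts coboundedly, every point stabilizer of $T(X)$ is conjugate to the stabilizer of $Y$. Apply Proposition~\ref{prop:trees} with $M=T(X)$, and then Proposition~\ref{prop:stab}. We see that it suffices to prove that a countable $L<G$ preserving $Y$ acts amenably.

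Start with a nonempty countable connected $L$--invariant subgraph of $Y$, and repeatedly add all circuits that share an edge with it. By \S\ref{sec:ggt}, each edge of $Y$ lies on finitely many circuits of each length. So the union $D$ is countable, connected and $L$--invariant.

Every vertex $y$ of $Y$ has a unique nearest vertex $\pi(y)$ in $D$. Indeed, two nearest vertices would be joined by an embedded path with nonempty interior outside $D$. Together with a path in $D$, it would form a circuit that shares an edge with $D$ and leaves $D$. The map $\pi$ is $L$--equivariant.

Let $S\subset L$ be finite, let $C=\max_{s\in S}d(o,so)$ and let $\epsilon>0$. Let $q$ be the asymptotic dimension of $X$. A partition of unity gives $R$ and probability measures $\theta(a)$ on the vertices of $X$, each with at most $q+1$ atoms, all within distance $R$ of the vertex $a$, such that $\|\theta(a)-\theta(b)\|\le\epsilon$ when $d(a,b)\le C$. For $x\in\Gamma$ write
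\[
\mu(x)=x\,\theta(x^{-1}o)=\sum_{i=0}^qw_i(x)\delta_{y_i(x)},\qquad d(o,y_i(x))\le R.
\]
Then $\|g\mu(x)-\mu(gx)\|\le\epsilon$ whenever $d(o,go)\le C$.

For $x\in G$, put $w_i(x)=\lim_\U w_i(x_n)$ and $y_i(x)=(y_i(x_n))_n\in Y$. Only finitely many atoms are involved, so the inequality persists for $g\in S$. Hence $x\mapsto\sum_iw_i(x)\delta_{\pi(y_i(x))}$ is $(S,\epsilon)$--equivariant. It is measurable, since each function $d(y_i(x),p)$ is. Thus $G$ is amenable over the vertex set of $D$.

The stabilizer in $G$ of a vertex is an ultraproduct of trivial groups or of conjugates of peripheral subgroups. It acts amenably by Lemma~\ref{lem:basic}(3), and Proposition~\ref{prop:stab} finishes the proof.
\end{proof}

\begin{rem}
The ultrapower of a simplicial tree is a ${}^*\Z$--tree. So Propositions~\ref{prop:trees} and~\ref{prop:stab} also show that a group acting on a tree is uniformly exact if its vertex stabilizers form a uniformly exact class. This covers amalgamated free products and HNN extensions over arbitrary subgroups.
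\end{rem}

\section{Uniform exactness of linear groups.}

The proof of the main theorem requires an analogue of Proposition~\ref{prop:trees} in which the tree is replaced by a space of norms. We prove it first, and then use it to lower the rank of a valuation one step at a time.

Let $\kappa$ be a countable field with a non--archimedean absolute value such that $\Lambda=\log|\kappa^\times|$ is dense in $\R$. Let $\kappa^\circ$ be its closed unit ball, and let $V=\kappa^d$. Denote by $\mathcal N$ the set of ultrametric norms on $V$ that are equivalent to the maximum norm, with the $\sigma$--algebra generated by the evaluations. The group $\GL_d(\kappa)$ acts on $\mathcal N$ by $gN=N\circ g^{-1}$.

Nonzero vectors $f_i$ are \emph{orthogonal} for $N$ if $N(\sum c_if_i)=\max|c_i|N(f_i)$ for all scalars $c_i$. A norm is \emph{split} if it has an orthogonal basis. The norms with an orthogonal basis of unit vectors form the countable orbit
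\[
\mathcal L\cong\GL_d(\kappa)/\GL_d(\kappa^\circ).
\]
Operators $g$ with $\|g-1\|_N<1$ are isometries of $N$, and they form a group $U_N$. For a subspace $W$, the function $\dist_N(\cdot,W)$ is a norm on $V/W$, again equivalent to a maximum norm.

Call $W$ \emph{essential} if it has an orthogonal basis and $\dist_N(v,W)<N(v)$ for all $v\ne0$. The span of a maximal orthogonal family is essential, because a vector with $\dist_N(v,W)=N(v)$ could be added to the family. Call a flag $0=W_0\subsetneq\dots\subsetneq W_m=V$ \emph{admissible} if each $W_{i+1}/W_i$ is essential in $V/W_i$. Every $N\in\mathcal N$ has an admissible flag.

\begin{lem}\label{lem:flag}
The group $U_N$ acts transitively on the admissible flags of $N$.
\end{lem}

\begin{proof}
We first note that for $\theta>1$ every subspace $W$ is the range of a projection $P$ with $\|P\|\le\theta$. By composing projections, we may assume that $W$ is a hyperplane. Choose $e\notin W$ with $N(e)\le\theta\dist(e,W)$. For $w\in W$ we get $N(ce)\le\theta N(w+ce)$, and hence $N(w)\le\theta N(w+ce)$, as required. For any $W$, the map $1-P$ then induces a section $V/W\to V$ of norm at most $\theta$.

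Let $W$ and $W'$ be essential, and let $(f_i)$ be an orthogonal basis of $W$. Choose $f_i'\in W'$ with $N(f'_i-f_i)<N(f_i)$. The map $\phi:W\to V$ given by $f_i\mapsto f'_i-f_i$ has norm less than $1$. For $\theta$ close to $1$, the operator $g=1+\phi P$ lies in $U_N$ and maps $W$ into $W'$. By symmetry the dimensions agree, so $gW=W'$.

Now suppose that two admissible flags agree up to $W_i$. The previous paragraph, applied to $V/W_i$, gives $\bar g$ with $\|\bar g-1\|<1$ that matches their next terms. Let $\pi:V\to V/W_i$ be the quotient map, and $\sigma$ a section of norm close to $1$. Then $1+\sigma(\bar g-1)\pi$ lies in $U_N$, fixes $W_i$ pointwise and induces $\bar g$. Isometries preserve admissibility, so we conclude by induction.
\end{proof}

For a flag $\mathcal W=(W_i)$ and $\tau>0$, put
\[
N^{\mathcal W,\tau}(v)=\max_{0\le i<m}e^{i\tau}\dist_N(v,W_i).
\]
Then $N\le N^{\mathcal W,\tau}\le e^{d\tau}N$ and $g(N^{\mathcal W,\tau})=(gN)^{g\mathcal W,\tau}$.

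\begin{lem}\label{lem:split}
If $\mathcal W$ is admissible for $N$, then $N^{\mathcal W,\tau}$ is split for every $\tau>0$. If $\mathcal W'$ is also admissible, then $N^{\mathcal W,\tau}=N^{\mathcal W',\tau}$ for all sufficiently small $\tau$.
\end{lem}

\begin{proof}
Write $N'=N^{\mathcal W,\tau}$. Lift an orthogonal basis of $W_{i+1}/W_i$ to vectors $f$ with $N(f)\le e^\tau\dist_N(f,W_i)$, and let $V_i$ be their span. For $v_i\in V_i$ we have
\[
N(v_i)\le e^\tau\dist_N(v_i,W_i),\qquad\text{whence}\qquad N'(v_i)=e^{i\tau}\dist_N(v_i,W_i).
\]
So the chosen basis of $V_i$ is orthogonal for $N'$. Given $v=\sum v_i\ne0$, let $i$ be the largest index at which $N'(v_i)$ is maximal. For $j<i$ we have $v_j\in W_i$. For $j>i$ we have
\[
N(v_j)\le e^{(1-j)\tau}N'(v_j)<e^{-i\tau}N'(v_i)=\dist_N(v_i,W_i).
\]
Hence $\dist_N(v,W_i)=\dist_N(v_i,W_i)$, and $N'(v)\ge N'(v_i)$. Thus the union of the chosen bases is orthogonal for $N'$.

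By Lemma~\ref{lem:flag}, $\mathcal W'=g\mathcal W$ with $g\in U_N$, so that $N^{\mathcal W',\tau}=gN'$. If $e^{d\tau}\|g-1\|_N<1$, then $g\in U_{N'}$ and $gN'=N'$.
\end{proof}

\begin{prop}\label{prop:norms}
The $\GL_d(\kappa)$--space $\mathcal N$ is amenable over $\mathcal L$.
\end{prop}

\begin{proof}
Enumerate the flags and the ordered bases of $V$. Orthogonality of a given basis and admissibility of a given flag are measurable conditions on $N$, since $V$ is countable. Put $D_\tau(N)=N^{\mathcal W,\tau}$, where $\mathcal W$ is the first admissible flag of $N$. By Lemma~\ref{lem:split}, this norm is split, and $D_\tau(gN)=gD_\tau(N)$ when $\tau$ is small enough, depending on $g$ and $N$. Given a measure $m$ and a finite set $S$, we can choose $\tau$ so that this equality holds for all $g\in S$ outside a set of arbitrarily small measure. Passing to the measure $(D_\tau)_*m$, we are reduced to the space of split norms.

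Let $N$ be split, with orthogonal basis $f=(f_i)$, and put $a_i=\log N(f_i)$. The set $E\subset\R/\Lambda$ of classes $[a_i]$ is the image of $\log N(V\setminus\{0\})$. So it depends neither on $f$ nor on the choice of $N$ in its orbit. For $h\in\R^E$ define
\[
N^{f,h}\Big(\sum c_if_i\Big)=\max_i|c_i|\,e^{a_i+h([a_i])}.
\]

Let $f'$ be another orthogonal basis, with $a'_j=\log N(f'_j)$ and $f_j'=\sum_ic_{ij}f_i$. Then $|c_{ij}|e^{a_i}\le e^{a'_j}$, and the inequality is strict unless $[a_i]=[a'_j]$. For small $h$ it follows that $N^{f,h}(f'_j)\le N^{f',h}(f'_j)$ for all $j$, so that $N^{f,h}\le N^{f',h}$. By symmetry,
\begin{equation}\label{eq:germ}
N^{f,h}=N^{f',h}\qquad\text{for all $h$ near $0$.}
\end{equation}

For each class $\xi\in E$, let $a_\xi$ be the first $a_i$ in that class. Choose independent random elements $\lambda_\xi\in\Lambda$ with laws $\nu_{\ell,j}(\Lambda\cap(-\infty,a_\xi])$, and put $h(\xi)=\lambda_\xi-a_\xi$. All the numbers $a_i+h([a_i])$ lie in $\Lambda$, so $N^{f,h}\in\mathcal L$. Let $\beta^f_{\ell,j}(N)$ be the law of $N^{f,h}$. Clearly $g\beta^f_{\ell,j}(N)=\beta^{gf}_{\ell,j}(gN)$.

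Since $\Lambda$ is dense, Lemma~\ref{lem:cutoff}(1) shows that the support of $h$ shrinks to $0$ as $j\to\infty$. Replacing $f$ by $f'$ changes each $a_\xi$ by an element of $\Lambda$. By Lemma~\ref{lem:cutoff}(2), this does not change the law of $h$ in the iterated limit. Together with \eqref{eq:germ}, this gives
\[
\lim_\ell\limsup_j\|\beta^f_{\ell,j}(N)-\beta^{f'}_{\ell,j}(N)\|=0.
\]
Taking for $f$ the first orthogonal basis of $N$, we obtain measurable maps satisfying \eqref{eq:pointwise}.
\end{proof}

Now let $K$ be either $\C$ or an algebraically closed field with a non--archimedean absolute value. Let $O$ be the valuation ring of ${}^*K$ given by the bounded sequences in the first case, and by the sequences in the closed unit ball in the second. Suppose that $\Gamma_n<\GL_d(K)$, so that $G<\GL_d({}^*K)$. Call a subgroup of $G$ \emph{integral} if it is conjugate in $\GL_d({}^*K)$ to a subgroup of $\GL_d(O)$.

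\begin{prop}\label{prop:integral}
Let $L<G$ be finitely generated. If every finitely generated integral subgroup of $L$ acts amenably, then so does $L$.
\end{prop}

\begin{proof}
Let $k\subset{}^*K$ be the algebraic closure of the field generated by the matrix entries of $L$. It is countable and has finite transcendence degree. By \S\ref{sec:val}, the rings between $O\cap k$ and $k$ form a chain
\[
O\cap k=O_0\subsetneq O_1\subsetneq\dots\subsetneq O_r=k.
\]
We show by induction on $q$ that a subgroup $H<L$ acts amenably if $cHc^{-1}\subset\GL_d(O_q)$ for some $c\in\GL_d(k)$. The case $q=0$ follows from the hypothesis, and the case $q=r$ gives the proposition. Let $q\ge1$.

\emph{Step 1: rescaling.} Choose $b\in O_q\setminus O_{q-1}$, and put $\lambda_n=\log|b_n|$. Then $\lambda_n>0$ for most $n$, and $\lim_\U\lambda_n=\infty$ if $K=\C$. For $a\in{}^*K$ let
\[
|a|_b=\lim\nolimits_\U|a_n|^{1/\lambda_n}\in[0,\infty].
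\]
The quotient $\mathbb K=\{|a|_b<\infty\}/\{|a|_b=0\}$ is a field, and $|\cdot|_b$ is a non--archimedean absolute value on it. We claim that
\[
O_q=\{a\in k:|a|_b<\infty\},\qquad O_{q-1}=\{a\in k:|a|_b\le1\}.
\]
Both sets on the right are rings in the chain. The first is $O_0[b]$, which equals $O_q$. The second omits $b$, and so lies in $O_{q-1}$. If some $a\in O_{q-1}$ had $|a|_b>1$, then $b/a^m\in O_0$ for large $m$, which would give $b\in O_{q-1}$. This proves the claim.

The image $\kappa$ of $O_q$ in $\mathbb K$ is the residue field of $O_q$. It is countable, and $\log|\kappa^\times|_b\supset\mathbb Q$ because $k$ contains the roots of $b$. Let $\bar h\in\GL_d(\kappa)$ be the image of $chc^{-1}$. In this way $H$ acts on $\mathcal N$ and on $\mathcal L$.

The map $\GL_d(O_q)\to\GL_d(\kappa)$ is onto, and the preimage of $\GL_d(\kappa^\circ)$ is $\GL_d(O_{q-1})$. So the stabilizers in $H$ of points of $\mathcal L$ act amenably, by induction. By Proposition~\ref{prop:stab}, it remains to show that $G$ is amenable over the $H$--set $\mathcal L$.

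\emph{Step 2: a nested family of norms.} For each $n$ and each $x_n\in\Gamma_n$, write $c_nx_n$ as the product of a matrix $u_n(x_n)$ and an upper triangular matrix, in that order. Here $u_n(x_n)$ is unitary if $K=\C$, and is an isometry of the maximum norm otherwise (Iwasawa decomposition). For $x\in G$ we obtain $u(x)\in\GL_d(\mathbb K)$, an isometry of the maximum norm. For $t\in\R^d$, let $N_t(w)=\max_ie^{t_i}|w_i|_b$ on $\mathbb K^d$, and put
\[
N_{x,t}(w)=N_t(u(x)^{-1}w)\qquad(w\in\kappa^d).
\]
Then $N_{x,t}\in\mathcal N$, and it depends measurably on $(x,t)$.

Let $S\subset H$ be finite, and let $e^C$ bound the entries of $\bar s^{\pm1}$ for $s\in S$. For $s\in S$ and $x\in G$, the matrix
\[
z=u(x)^{-1}\bar s^{-1}u(sx)
\]
is upper triangular, and the entries of $z^{\pm1}$ are bounded by $e^C$. Write $z=v\delta$, with $\delta$ diagonal and $v$ upper unipotent. The entries of $v$ are bounded by $e^{2C}$. If $t_j-t_i>2C$ for all $i<j$, then $\|v-1\|_{N_t}<1$, and so $N_t\circ z=N_t\circ\delta$. For such $t$ we therefore have
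\begin{equation}\label{eq:shift}
sN_{x,t}=N_{sx,\,t+\sigma(s,x)},\qquad\sigma(s,x)=(\log|z_{ii}|_b)_i\in[-C,C]^d.
\end{equation}

\emph{Step 3: averaging.} Let $R>2C$ and $Q=\prod_{i=1}^d[2iR,(2i+1)R]$. Then \eqref{eq:shift} holds for all $t\in Q$. Let $m$ be a probability measure on $G$. Push the product of $m$ and normalized Lebesgue measure on $Q$ forward to $\mathcal N$ by $(x,t)\mapsto N_{x,t}$. For this measure, the set $S$ and a given $\epsilon$, Proposition~\ref{prop:norms} provides $\beta:\mathcal N\to\Prob(\mathcal L)$. Put
\[
\eta(x)=\frac1{|Q|}\int_Q\beta(N_{x,t})\,dt.
\]
For $\sigma\in[-C,C]^d$ we have $|Q\triangle(Q+\sigma)|\le 2dC|Q|/R$. So \eqref{eq:shift} gives
\[
\int\|s\eta(x)-\eta(sx)\|\,dm(x)\le\epsilon+\frac{2dC}R\qquad(s\in S).
\]
Since $\epsilon$ and $R$ are arbitrary, the induction is complete.
\end{proof}

\begin{thm}\label{thm:main}
Every finitely generated subgroup of $\GL_d$ over any field is uniformly exact.
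\end{thm}

\begin{proof}
We have $\Gamma<\GL_d(A)$ for a finitely generated domain $A$. Take the absolute values of Lemma~\ref{lem:places}. Each comes from an embedding of $A$ into a field $K$ as above, and so gives a notion of integral subgroup of $G={}^*\Gamma$. Integrality passes to subgroups. Apply Proposition~\ref{prop:integral} once for each absolute value. In view of Lemma~\ref{lem:basic}(4), we need only show that a finitely generated $L<G$ which is integral for all of them acts amenably.

Let $g=(g_n)\in L$. Each coefficient of its characteristic polynomial lies in ${}^*A$ and in all the rings $O$. By Lemma~\ref{lem:places}, the characteristic polynomial of $g_n$ is therefore the same for most $n$.

Choose a finitely generated free group $F$ and homomorphisms $\pi_n:F\to\Gamma$ such that $\pi=(\pi_n)$ maps $F$ onto $L$. Let $\bar K$ be an algebraically closed field containing $A$. By the Hilbert basis theorem, applied to the variety of pairs of representations, there is a finite $W\subset F$ with this property: two representations $F\to\GL_d(\bar K)$ with the same characteristic polynomials on $W$ have the same ones on all of $F$. By the Brauer--Nesbitt theorem, the semisimplifications of the $\pi_n$ are then isomorphic for most $n$. Let $N$ be their common kernel. The group $Q=F/N$ is linear, hence exact \cite{GHW}.

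For most $n$ we have $\ker\pi_n\subset N$, and $\pi_n(N)$ is upper unipotent in a suitable basis, so nilpotent of class less than $d$. Hence $F\to Q$ factors through $L$, and the kernel $\pi(N)$ of $L\to Q$ is nilpotent.

The map $F\to Q$ also factors through $\pi_n(F)$. Using coset representatives, extend $\pi_n(F)\to Q$ to a $\pi_n(F)$--equivariant map $\Gamma\to Q$. Compose it with a fixed almost equivariant map $Q\to\Prob(Q)$ having finitely many values, and take the ultraproduct. This shows that $G$ is amenable over the $L$--set $Q$. The stabilizers are nilpotent, so $L$ acts amenably by Proposition~\ref{prop:stab}.
\end{proof}

\begin{thm}\label{thm:discrete}
For each $d$, the class of all discrete subgroups of $\GL_d(\C)$ is uniformly exact.
\end{thm}

\begin{proof}
Let $\Gamma_n<\GL_d(\C)$ be discrete. By Proposition~\ref{prop:integral} and Lemma~\ref{lem:basic}(4), it is enough to show that a finitely generated integral $L<G$ acts amenably. After conjugating the groups $\Gamma_n$, we have a homomorphism $\st:L\to\GL_d(\C)$ given by $\st(g)=\lim_\U g_n$.

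Let $\Omega$ be the Zassenhaus neighborhood, and let $L_0$ be generated by $\st^{-1}(\Omega)$. The groups generated by $\Gamma_n\cap\Omega$ are nilpotent of class at most $2d^2$, so $L_0$ is nilpotent. Let $H$ and $H_0$ be the closures of $\st(L)$ and $\st(L_0)$. Then $H_0$ is nilpotent, and it is open in $H$ since it contains $H\cap\Omega$. Thus $H/H_0$ is a countable $L$--set. Its stabilizers are solvable, because $\ker\st\subset L_0$.

Let $B$ be the group of upper triangular matrices. Since $B$ is amenable, the closed subgroup $H$ acts topologically amenably on the compact space $\GL_d(\C)/B$ \cite[\S2.2]{ADR}. That is, there are weak$^*$ continuous maps from this space to the probability measures on $H$ which are asymptotically equivariant in norm. Push these measures forward to $H/H_0$, and precompose with the measurable $L$--equivariant map $x\mapsto\lim_\U x_nB$. It follows that $G$ is amenable over $H/H_0$, and Proposition~\ref{prop:stab} applies.
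\end{proof}

\begin{rem}
Theorem~\ref{thm:main} fails without finite generation. Reduce a free pair in $\SL_2(\mathbb F_p[t])$ modulo irreducible polynomials of growing degree. This gives marked finite subgroups of $\SL_2(\overline{\mathbb F}_p)$ that converge to the free group. The sum of the two generators and their inverses has norm $4$ in each finite group, and norm $2\sqrt3$ in the limit. By Theorem~\ref{thm:strong} below, $\SL_2(\overline{\mathbb F}_p)$ is not uniformly exact.
\end{rem}

\section{Applications.}

In this section $\mathcal C$ is either the class of discrete subgroups of $\GL_d(\C)$, or consists of one of the groups in Corollary~\ref{cor:mcg}, Theorem~\ref{thm:relhyp} or Theorem~\ref{thm:main}. The first two applications extend to these groups the conclusions of \cite{Oz26}.

\subsection{Norms and moments.}

Let $\lambda$ be the regular representation, and $\tau$ the canonical trace. For $a\in\C[\Gamma]$ put $\|a\|_{2q}=\tau((a^*a)^q)^{1/2q}$. These numbers increase to $\|\lambda(a)\|$. The next estimate makes the convergence independent of the lengths of the elements in the support of $a$.

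\begin{subthm}\label{thm:moments}
Let $R=R(k,\epsilon)$ be as in Definition~\ref{def:ue}. If $\Gamma\in\mathcal C$ and $a\in\C[\Gamma]$ is supported on at most $k$ elements, then for every $q\ge1$,
\[
\|\lambda(a)\|\le(2k+1)^{R/2q}\|a\|_{2q}+\epsilon\|a\|_{\ell^1}.
\]
\end{subthm}

\begin{proof}
Let $S$ be the support of $a$, and take $\eta$ as in Definition~\ref{def:ue}. Let $P$ be the projection onto $\ell^2(B_S(R))$; its rank is at most $(2k+1)^R$. Put $\xi_x=\eta(x)^{1/2}$, and define an isometry $V:\ell^2(\Gamma)\to P\ell^2(\Gamma)\otimes\ell^2(\Gamma)$ by
\[
V\delta_x=\sum_g\xi_x(g)\,\delta_g\otimes\delta_{g^{-1}x}.
\]
For $s\in S$ we have $V^*(P\lambda(s)P\otimes1)V\delta_x=\langle s\xi_x,\xi_{sx}\rangle\delta_{sx}$. The coefficient differs from $1$ by $\frac12\|s\xi_x-\xi_{sx}\|_2^2\le\epsilon$. Thus $\lambda(S)$ factors to within $\epsilon$, by unital completely positive maps, through matrices of size at most $(2k+1)^R$. In particular,
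\[
\|\lambda(a)\|\le\|P\lambda(a)P\|+\epsilon\|a\|_{\ell^1}.
\]
With $b=\lambda(a^*a)$, Jensen's inequality gives
\[
\|P\lambda(a)P\|^{2q}\le\|PbP\|^q\le\|Pb^qP\|\le\operatorname{Tr}(Pb^qP)\le(2k+1)^R\tau(b^q).\qedhere
\]
\end{proof}

\subsection{Strong convergence of marked groups.}

Let $F$ be a finitely generated free group. Homomorphisms $\pi_n:F\to\Gamma_n$ \emph{converge} to $\pi:F\to L$ if the indicator functions of their kernels converge pointwise to that of $\ker\pi$.

\begin{subthm}\label{thm:strong}
If $\Gamma_n\in\mathcal C$ and $\pi_n$ converges to $\pi$, then
\[
\lim_n\|\lambda_{\Gamma_n}(\pi_n(a))\|=\|\lambda_L(\pi(a))\|\qquad(a\in\C[F]).
\]
\end{subthm}

\begin{proof}
For fixed $q$, we have $\|\pi_n(a)\|_{2q}=\|\pi(a)\|_{2q}$ for all large $n$. By Theorem~\ref{thm:moments}, $\|\pi_n(a)\|_{2q}$ tends to $\|\lambda_{\Gamma_n}(\pi_n(a))\|$ as $q\to\infty$, uniformly in $n$. So the two limits may be interchanged.
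\end{proof}

\subsection{The possible values of the spectral gap.}

For $s=(s_1,\dots,s_k)\in\Gamma^k$ put
\[
\operatorname{gap}(s)=1-\frac1{2k}\Big\|\sum_{i=1}^k\big(\lambda(s_i)+\lambda(s_i)^*\big)\Big\|.
\]
Fujiwara and Sela \cite{FS} proved that the growth rates of a non--elementary hyperbolic group form a well--ordered set. Their scheme of proof, with Theorem~\ref{thm:strong} supplying the continuity, gives a spectral counterpart.

\begin{subthm}
Let $\Gamma$ be a finitely generated linear group or a hyperbolic group. For each $k$, the set $\{\operatorname{gap}(s):s\in\Gamma^k\}$ is well ordered. The same holds for the set of gaps of all $k$--tuples that generate discrete subgroups of $\GL_d(\C)$.
\end{subthm}

\begin{proof}
Suppose that a sequence of $k$--tuples has strictly decreasing gaps. Regard the tuples as homomorphisms $\pi_n$ defined on the free group $F$ of rank $k$. After passing to a subsequence, they converge to a surjection $\pi:F\to L$.

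In $\GL_d$ over a field, every system of equations in $k$ variables is equivalent to a finite subsystem, by the Hilbert basis theorem. The same is true in a hyperbolic group \cite{WR}. Applying this to $\ker\pi$, we see that $\pi_n$ factors through $\pi$ for large $n$.

Return probabilities of a random walk can only increase under a homomorphism. So $\operatorname{gap}(\pi_n)\le\operatorname{gap}(\pi)$ for large $n$. But $\operatorname{gap}(\pi_n)\to\operatorname{gap}(\pi)$ by Theorem~\ref{thm:strong}, and a strictly decreasing sequence lies strictly above its limit.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} S. Adams, \emph{Boundary amenability for word hyperbolic groups and an application to smooth dynamics of simple groups}, Topology \textbf{33} (1994), 765--783.

\bibitem{ADR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, Monogr. Enseign. Math. 36, Geneva, 2000.

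\bibitem{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES \textbf{122} (2015), 1--64.

\bibitem{BGH} M. Bestvina, V. Guirardel and C. Horbez, \emph{Boundary amenability of $\operatorname{Out}(F_N)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

\bibitem{Bow} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012), 1250016.

\bibitem{BDS} N. P. Brown, K. Dykema and D. Shlyakhtenko, \emph{Topological entropy of free product automorphisms}, Acta Math. \textbf{189} (2002), 1--35.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{Ch} I. Chiswell, \emph{Introduction to $\Lambda$-trees}, World Scientific, 2001.

\bibitem{EP} A. J. Engler and A. Prestel, \emph{Valued fields}, Springer, 2005.

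\bibitem{FS} K. Fujiwara and Z. Sela, \emph{The rates of growth in a hyperbolic group}, Invent. Math. \textbf{233} (2023), 1427--1470.

\bibitem{GI} O. Goldman and N. Iwahori, \emph{The space of $p$-adic norms}, Acta Math. \textbf{109} (1963), 137--177.

\bibitem{GHW} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES \textbf{101} (2005), 243--268.

\bibitem{HP} M. Hagen and H. Petyt, \emph{Projection complexes and quasimedian maps}, Algebr. Geom. Topol. \textbf{22} (2022), 3277--3304.

\bibitem{Ha} U. Hamenst\"adt, \emph{Geometry of the mapping class groups I: Boundary amenability}, Invent. Math. \textbf{175} (2009), 545--609.

\bibitem{Hr} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. \textbf{10} (2010), 1807--1856.

\bibitem{Ki} Y. Kida, \emph{The mapping class group from the viewpoint of measure equivalence theory}, Mem. Amer. Math. Soc. \textbf{196} (2008), no.~916.

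\bibitem{LM} L. Louder and M. Magee, \emph{Strongly convergent unitary representations of limit groups}, J. Funct. Anal. \textbf{288} (2025).

\bibitem{MS} J. W. Morgan and P. B. Shalen, \emph{Valuations, trees, and degenerations of hyperbolic structures, I}, Ann. of Math. \textbf{120} (1984), 401--476.

\bibitem{Os} D. Osin, \emph{Asymptotic dimension of relatively hyperbolic groups}, Int. Math. Res. Not. (2005), no.~35, 2143--2161.

\bibitem{Oz06} N. Ozawa, \emph{Boundary amenability of relatively hyperbolic groups}, Topology Appl. \textbf{153} (2006), 2624--2630.

\bibitem{Oz26} N. Ozawa, \emph{Uniform amenability at infinity}, preprint, 2026.

\bibitem{Ra} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{WR} R. Weidmann and C. Reinfeldt, \emph{Makanin--Razborov diagrams for hyperbolic groups}, Ann. Math. Blaise Pascal \textbf{26} (2019), 119--208.

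\end{thebibliography}

\end{document}
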